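\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{On Zeros of Odd Order of $L$-functions of Degree Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\begin{quotation}
It is proved that a positive proportion of the zeros of every cuspidal automorphic $L$-function of degree three over $\mathbb{Q}$ have odd multiplicity. It is also proved that the quotient of a cuspidal $L$-function of degree $n+1$ by one of degree $n$ has $\gg T\log T$ poles up to height $T$. Neither result assumes the Riemann hypothesis, a density hypothesis or the Ramanujan conjecture.
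\end{quotation}

\section{Introduction}

The subject of this paper is the multiplicity of the zeros of $L$-functions. Almost all zeros of a cuspidal $L$-function over $\mathbb{Q}$ are expected to be simple. In 1942 Selberg \cite{selberg42} proved that a positive proportion of the zeros of the zeta function are sign changes on the critical line, and so have odd order. More than two thirds of these zeros are now known to be simple (\cite{af}, \cite{lamzouri}). In degree two, Hafner \cite{hafner} extended Selberg's theorem to holomorphic cusp forms of level one, and simple zeros have been studied by many authors (see \cite{cg}, \cite{booker16}, \cite{mn}, \cite{defaveri}).

These methods stop at degree three. The mollified moments they need are available only after averaging over a family, as in \cite{cklt}. Even on the Riemann hypothesis, the pair correlation theorem of \cite{rs} with the Fej\'er kernel bounds the average multiplicity only by $28/9$, which allows every zero to be double. To our knowledge the best result for an individual $L$-function is due to Booker \cite{booker15}, who showed that there are infinitely many zeros of odd order. Our goal is to find the true order of magnitude of their number.

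We write non-trivial zeros as $\rho=\beta+i\gamma$. By a cusp form on $GL(n)$ we mean a unitary cuspidal automorphic representation of $GL_n(\mathbb{A}_{\mathbb{Q}})$.

\begin{theorem}
\label{thm_odd}
Let $\pi$ be a cusp form on $GL(3)$. There is $c>0$ such that, for all large $T$, the function $L(s,\pi)$ has at least $cT\log T$ distinct zeros of odd order with $T<\gamma\leq 2T$.
\end{theorem}

On the Riemann hypothesis for $L(s,\pi)$, it follows that the associated Hardy function changes sign $\gg T\log T$ times in $[T,2T]$. We know of no earlier proof even of this conditional statement.

The same method applies to a question about common zeros. For two different $L$-functions of equal degree, Murty and Murty \cite{mm} showed that the quotient has $\gg T$ zeros and poles up to height $T$. Bombieri and Perelli \cite{bp} obtained $\gg T\log T$ poles under orthogonality and density hypotheses. The problem is different when the numerator has the larger degree, because then the quotient has many zeros whether or not it has any poles. If the degrees differ by one, it is known that there are infinitely many poles (\cite{booker15}; see \cite{raghunathan} for earlier special cases).

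\begin{theorem}
\label{thm_poles}
Let $\pi$ and $\pi'$ be cusp forms on $GL(n+1)$ and $GL(n)$, where $n\geq1$. There is $c>0$ such that, for all large $T$, the quotient $L(s,\pi)/L(s,\pi')$ has at least $cT\log T$ poles with $T<\gamma\leq 2T$, counted with multiplicity.
\end{theorem}

For example, the $L$-function of an elliptic curve over $\mathbb{Q}$ fails to cancel a positive proportion of Riemann's zeros.

Both theorems are cases of one statement. Let $\pi_1,\ldots,\pi_J$ be pairwise non-isomorphic cusp forms on $GL(n_1),\ldots,GL(n_J)$, and let $a_1,\ldots,a_J$ be real numbers. For large $\re s$ define, by means of the Euler products,
\begin{equation*}
H(s):=\prod_{j}L(s,\pi_j)^{a_j},\qquad\text{and put}\qquad d:=\sum_j a_jn_j,\qquad \theta:=\sum_j a_j^2 .
\end{equation*}
Let $m_j(\rho)$ be the multiplicity of $\rho$ as a non-trivial zero of $L(s,\pi_j)$, and let $m(\rho):=\sum_j a_jm_j(\rho)$. We call $\rho$ \emph{singular} if $m(\rho)\notin\{0,1,2,\ldots\}$. The singular points are poles or branch points of $H$, and we count them by
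\begin{equation*}
\mathcal{N}_{\mathrm{sing}}(T):=\sum_{\substack{\rho\text{ singular}\\ T<\gamma\leq 2T}}\max\{1,-m(\rho)\}.
\end{equation*}

\begin{theorem}
\label{thm_main}
Suppose that either

(i) $\theta<1$ and $0<d\leq 3/2$, or

(ii) $\theta>1$ and $0<d\leq 1$.

\noindent Then $\mathcal{N}_{\mathrm{sing}}(T)\geq cT\log T$ for some $c>0$ and all large $T$.
\end{theorem}

Theorem \ref{thm_odd} is the case $H=L(s,\pi)^{1/2}$, where $d=3/2$ and $\theta=1/4$. Theorem \ref{thm_poles} is the case $H=L(s,\pi)/L(s,\pi')$, where $d=1$ and $\theta=2$. The conclusion of Theorem \ref{thm_odd} also holds for the Dedekind zeta function of every cubic field, since its square root has $d=3/2$ and $\theta\in\{1/2,3/4\}$.

The proof has some parallels with Kargin's paper \cite{kargin} on the fluctuations of Riemann's zeros. There a property of individual zeros is restated as a property of the counting function, that is, of the argument of the zeta function. Selberg's approximation formula \cite{selberg46} replaces the argument by a sum over primes, and the moments of this sum show that its values at nearby points are logarithmically correlated. We study multiplicities instead of positions. If nearly all zeros have even order, then the parity of the counting function rarely changes, and this fixes the argument of $L(s,\pi)^{1/2}$ modulo $\pi$ over long runs of zeros. We show that the logarithmic correlations of the prime sum are incompatible with this constraint.

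The main obstacle is that Selberg's formula is used in \cite{kargin} together with a density theorem, and no suitable density theorem is known in degree three. We prove that if the conclusion of Theorem \ref{thm_main} fails, then a weak density theorem holds, and that this weak theorem is enough.

Several other ingredients have precedents. The idea of treating $L(s,\pi)^{1/2}$ as an $L$-function of degree $3/2$ is Booker's. His converse theorem builds on \cite{kp} and allows finitely many singularities, whereas we must allow $o(T\log T)$ of them, and we do not use that theorem. Heath-Brown \cite{hb} compared fractional powers of the zeta function with their truncated Dirichlet series. Milinovich and Ng \cite{mn} detected simple zeros through an imbalance between the two halves of an approximate functional equation. Small and large primes are treated separately, as they are in \cite{radsound}. The power law in Theorem \ref{thm_moments} below is familiar from the holomorphic multiplicative chaos \cite{nps}.

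Section \ref{sec_outline} deduces Theorem \ref{thm_main} from two intermediate theorems. Section \ref{sec_tools} collects standard facts and mean value estimates. Section \ref{sec_density} proves the weak density theorem, and Section \ref{sec_approx} uses it to approximate $H$ by sums over primes. Sections \ref{sec_symmetry} and \ref{sec_moments} prove the two intermediate theorems. Section \ref{sec_conclusion} has some closing remarks.

\section{Outline of the Proof}
\label{sec_outline}

Let $\LL:=\log T$, and let $t$ be a random variable uniformly distributed on $[T,2T]$. The symbols $\PP$, $\E$ and $\Vert\cdot\Vert_r$ refer to this distribution. Implied constants may always depend on $H$, and $o(1)$ refers to $T\rightarrow\infty$ with all other parameters fixed. Write
\begin{equation*}
-\frac{H'}{H}(s)=\sum_n\frac{\Lambda(n)c(n)}{n^s}.
\end{equation*}
For a parameter $\eta\in(0,1/4)$, define $Q(s)$ and the coefficients $h(n)$ by
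\begin{equation*}
Q(s):=\sum_{T^\eta<p\leq T}\frac{c(p)}{p^s},\qquad e^{Q(s)}=\sum_n\frac{h(n)}{n^s}.
\end{equation*}

By a \emph{test function} we mean a real smooth function $\varphi$, compactly supported in $(0,1)$, whose transform
\begin{equation*}
\psi(z):=\frac{1}{2\pi}\int\varphi(u)e^{uz}\,du
\end{equation*}
satisfies $\psi(ix)\ll\exp(-|x|^{4/5})$ for real $x$. Every subinterval of $(0,1)$ supports a non-zero test function. For instance, one can translate the infinite convolution of the uniform densities on intervals of lengths $\ell k^{-6/5}$, $k\geq1$, with $\ell$ small. We define the random variable
\begin{equation*}
X(\varphi):=\sum_n\frac{h(n)}{n^{1/2+it}}\,\varphi\Big(\frac{\log n}{\LL}\Big),
\end{equation*}
and we let $X_0(\varphi)$ be the part of this sum in which $n$ has no prime factor above $T^{1/2}$.

\begin{theorem}
\label{thm_moments}
Let $\theta>0$ and let $\varphi$ be a test function.

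(i) For fixed $\eta$, the limits $M_\eta:=\lim_T\sum_{n\leq T}|h(n)|^2/n\geq1$ and $V_\eta(\varphi):=\lim_T\Vert X(\varphi)\Vert_2^2$ exist, and
\begin{equation*}
\lim_{\eta\rightarrow0}\frac{V_\eta(\varphi)}{M_\eta}=\theta\int\varphi(u)^2u^{\theta-1}\,du .
\end{equation*}

(ii) Suppose that $\varphi$ is supported in $(0,7/12)$. Then $\Vert X_0(\varphi)\Vert_2^2$ and $\E X(\varphi)\overline{X_0(\varphi)}$ have a common limit $V^0_\eta(\varphi)$, and
\begin{equation*}
\liminf_{\eta\rightarrow0}\frac{V^0_\eta(\varphi)}{M_\eta}\geq\theta\int\varphi(u)^2\Big(u^{\theta-1}-2\big(u-\tfrac12\big)_+^{\theta}\Big)du .
\end{equation*}

(iii) Under the same condition on the support, $\Vert X_0(\varphi)\Vert_{12/5}=O_{\eta,\varphi}(1)$.
\end{theorem}

If Theorem \ref{thm_main} is false, then along some sequence $T\rightarrow\infty$ we have
\begin{equation}
\mathcal{N}_{\mathrm{sing}}(T)=o(T\LL). \label{hyp}
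\end{equation}
The second theorem says that in this case the frequencies $u$ and $d-u$ are tied to each other.

\begin{theorem}
\label{thm_symmetry}
Suppose that $0<d\leq3/2$ and that (\ref{hyp}) holds along a sequence. Then there is a subsequence with the following property. Let $\varphi$ be a test function supported in $(0,7/12)$ such that $\varphi^*(u):=\varphi(d-u)$ is also a test function. Let $\eta$ be sufficiently small and let $\varepsilon>0$. For all large $T$ in the subsequence there is an event $\mathcal{A}$ with $\PP(\mathcal{A})\geq1-\varepsilon$ and
\begin{equation*}
\Vert X(\varphi)\one_{\mathcal{A}}\Vert_2\leq\Vert X(\varphi^*)\Vert_2+C\eta^{1/8}M_\eta^{1/2}+\varepsilon .
\end{equation*}
The constant $C$ depends only on $H$ and $\varphi$.
\end{theorem}

\textbf{Proof of Theorem \ref{thm_main}:} We claim that there is $u\in(0,7/12)$ with $d-u\in(0,1)$ and
\begin{equation}
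u^{\theta-1}-2\big(u-\tfrac12\big)_+^{\theta}>(d-u)^{\theta-1}. \label{imbalance}
\end{equation}
If $\theta<1$ and $d\leq1$, any sufficiently small $u$ works. If $\theta<1$ and $1<d\leq3/2$, let $u$ decrease to $d-1$. The left side tends to $(d-1)^{\theta-1}>1$ and the right side tends to $1$. If $\theta>1$ and $d\leq1$, take $u=d/2+r$ with $r>0$ small. Then $u^{\theta-1}-(d-u)^{\theta-1}\gg r$, while $(u-1/2)_+^\theta\leq r^\theta$. This proves the claim.

Fix a non-zero test function $\varphi$ on whose support all these conditions hold, and assume (\ref{hyp}). Write $X=X(\varphi)$ and $X_0=X_0(\varphi)$. By H\"older's inequality,
\begin{equation*}
|\E X\overline{X_0}|\leq\Vert X\one_{\mathcal{A}}\Vert_2\Vert X_0\Vert_2+\Vert X\Vert_2\Vert X_0\Vert_{12/5}\,\varepsilon^{1/12}.
\end{equation*}
We insert Theorem \ref{thm_symmetry}, let $T\rightarrow\infty$, and then let $\varepsilon\rightarrow0$. By Theorem \ref{thm_moments}, this gives
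\begin{equation*}
V_\eta^0(\varphi)^{1/2}\leq V_\eta(\varphi^*)^{1/2}+C\eta^{1/8}M_\eta^{1/2}.
\end{equation*}
Now we divide by $M_\eta^{1/2}$ and let $\eta\rightarrow0$. The result is
\begin{equation*}
\int\varphi(u)^2\Big(u^{\theta-1}-2\big(u-\tfrac12\big)_+^{\theta}\Big)du\leq\int\varphi(u)^2(d-u)^{\theta-1}\,du,
\end{equation*}
which contradicts (\ref{imbalance}). $\square$

\section{Mean Values}
\label{sec_tools}

We begin with the facts about $L$-functions that will be used (see Chapter 5 of \cite{ik} and Section 2 of \cite{rs}). Each $L(s,\pi_j)$ is entire unless it equals $\zeta(s+i\tau_j)$ for some real $\tau_j$, and it has polynomial growth in vertical strips. Its trivial zeros lie in $\re s<1/2$. Its non-trivial zeros lie in $0\leq\beta\leq1$ and are invariant under $\rho\mapsto1-\overline{\rho}$. There are $O(\log(|V|+2))$ of them with $|\gamma-V|\leq2$, and
\begin{equation}
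\sum_{T<\gamma\leq2T}m(\rho)=(d+o(1))\frac{T\LL}{2\pi}. \label{count}
\end{equation}
The Hadamard product and Stirling's formula give
\begin{equation}
\re\frac{H'}{H}(s)=\sum_\rho m(\rho)\re\frac{1}{s-\rho}-\frac d2\LL+O(1) \label{hadamard}
\end{equation}
for $1/2\leq\re s\leq1$ and $T/2\leq\im s\leq3T$. They also give, for $\re s=1/2$ and $V\leq\im s\leq V+1$,
\begin{equation}
\frac{L'}{L}(s,\pi_j)=\sum_{|\gamma-V|\leq2}\frac{m_j(\rho)}{s-\rho}+O(\log(|V|+2)). \label{partial}
\end{equation}

The coefficients satisfy $c(n)\ll n^{1/2-\delta_0}$ for some $\delta_0>0$, and
\begin{equation}
\sum_{n\leq x}\frac{\Lambda(n)|c(n)|^2}{n}\sim\theta\log x,\qquad\sum_p\sum_{k\geq2}\frac{|c(p^k)|^2\log^2p}{p^k}<\infty. \label{primes}
\end{equation}
For the first statement, recall that $L(s,\pi_i\times\widetilde{\pi}_j)$ has a simple pole at $s=1$ if $i=j$, and is regular and non-zero there otherwise (\cite{shahidi}). Hence $\sum\Lambda(n)|c(n)|^2n^{-\sigma}\sim\theta/(\sigma-1)$ as $\sigma\downarrow1$, and Karamata's Tauberian theorem applies. In the second statement, large $k$ are covered by the bound on $c(n)$. For each fixed $k$, convergence is Hypothesis H of Rudnick and Sarnak. It is proved in \cite{rs} for degrees up to three, in \cite{kim} for degree four, and in \cite{jiang} for all degrees. In particular, Theorem \ref{thm_odd} needs only \cite{rs}.

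We use the mean value theorem of \cite{mv} in the form
\begin{equation}
\frac1T\int_V^{V+T}\Big|\sum_{n\leq N}\alpha_nn^{-i\tau}\Big|^2d\tau=\Big(1+O\Big(\frac NT\Big)\Big)\sum_{n\leq N}|\alpha_n|^2, \label{mvt}
\end{equation}
which is uniform in $V$. We also use the elementary inequality
\begin{equation}
\sup_I|f|^2\leq2\int_I\big(|f|^2+|f'|^2\big), \label{sobolev}
\end{equation}
valid on every segment $I$ of length at least $1$.

Near the random height $t$ we work in the coordinate $z=y+ix$ given by
\begin{equation*}
s=\frac12+it+\frac{z}{\LL}.
\end{equation*}
Thus the critical line is $y=0$. A function of $s$ is regarded as a random function of $z$ and is denoted by the same letter. Derivatives are taken in $z$, except in the expressions $H'/H$ and $L'/L$. A zero $\rho$ has the coordinate $z_\rho=b_\rho+ix_\rho$, where
\begin{equation*}
b_\rho:=(\beta-\tfrac12)\LL,\qquad x_\rho:=(\gamma-t)\LL .
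\end{equation*}

\begin{lemma}
\label{lem_average}
Let $0\leq\alpha(\rho)\ll\sum_jm_j(\rho)$. Let $k(b,x)\geq0$ be a fixed function such that, for some constant $C$, $\int k(b,x)dx\leq C$ for all $b$, and $k(b,x)\leq C(1+|b|)/x^2$ for $|x|\geq C$. Then
\begin{equation*}
\E\sum_\rho\alpha(\rho)k(b_\rho,x_\rho)=\frac{1}{T\LL}\sum_{T<\gamma\leq2T}\alpha(\rho)\int k(b_\rho,x)\,dx+o(1).
\end{equation*}
\end{lemma}

\textbf{Proof:} The quantity $T\LL\,\E k(b_\rho,x_\rho)$ is the integral of $k(b_\rho,x)$ over $(\gamma-2T)\LL\leq x\leq(\gamma-T)\LL$. Let $\Delta$ be the distance from $\gamma$ to $\{T,2T\}$. Since $|b_\rho|\leq\LL$, this integral differs from $\one_{T<\gamma\leq2T}\int k(b_\rho,x)dx$ by $O(1/(1+\Delta))$, and by $O(T/\gamma^2)$ if $|\gamma|\geq4T$. The sum of these errors with the weights $\alpha(\rho)$ is $O(\LL^2)$. $\square$

Besides $Q$, we need the Dirichlet polynomials
\begin{align*}
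P(s)&:=\frac1\LL\sum_{n\leq T}\frac{\Lambda(n)c(n)}{n^s}, & A(s)&:=\sum_{p^k\leq T^\eta}\frac{c(p^k)}{kp^{ks}},\\
D(s)&:=\sum_{n\leq T}\frac{h(n)}{n^s}, & Q_2(s)&:=\sum_{\substack{T^\eta<p^k\leq T\\k\geq2}}\frac{c(p^k)}{kp^{ks}}.
\end{align*}
The sum $A+Q+Q_2$ is the Dirichlet series of $\log H$ truncated at $T$, and its derivative in $z$ is $-P$.

\begin{lemma}
\label{lem_sums}
Uniformly for $\re z\geq0$, we have

(i) $\E|A(z)-A(0)|^2\ll\log(1+\eta^2|z|^2)$ and $\E|A'(z)|^2\ll\eta^2$;

(ii) $\E|P(z)|^2\ll(1+\re z)^{-2}$;

(iii) $\E\big(|Q(z)|^2+|D(z)|^2+|D'(z)|^2\big)\ll_\eta1$;

(iv) $\E\big(|Q_2(z)|^2+|Q_2'(z)|^2\big)=o(1)$.

\noindent In each case the same bound holds for the sum of the squared moduli of the coefficients of $n^{-it}$.
\end{lemma}

\textbf{Proof:} By (\ref{mvt}) it is enough to bound the sums of squares. For $A(z)-A(0)$ this sum is
\begin{equation*}
\ll\sum_{1<n\leq T^\eta}\frac{\Lambda(n)|c(n)|^2}{n\log n}\min\Big\{1,\frac{|z|\log n}{\LL}\Big\}^2 .
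\end{equation*}
By (\ref{primes}), the terms with $\log n\leq\LL/|z|$ contribute $O(\min\{1,\eta|z|\}^2)$, and each further dyadic range of $\log n$ contributes $O(1)$. The bounds for $A'$ and $P$ follow by partial summation from $\sum_{n\leq x}\Lambda(n)^2|c(n)|^2/n\ll\log^2x$. Next, $\sum_{T^\eta<p\leq T}|c(p)|^2/p\ll_\eta1$, and $\sum|h(n)|^2/n$ is at most the exponential of this sum. This gives (iii). Finally, the sums in (iv) are bounded by a tail of the convergent series in (\ref{primes}). $\square$

\section{Zeros far from the critical line}
\label{sec_density}

In this section and the next two we assume that $0<d\leq3/2$, and $T$ runs through a sequence on which (\ref{hyp}) holds.

Let $\ZZ$ be the set of $\rho$ with $m(\rho)\neq0$. For $\rho\in\ZZ$ put
\begin{equation*}
w(\rho):=\max\{1,m(\rho)\},\qquad e(\rho):=w(\rho)-m(\rho)\geq0 .
\end{equation*}
Then $e(\rho)=0$ unless $\rho$ is singular, and by (\ref{hyp}),
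\begin{equation}
\sum_{\substack{\rho\text{ singular}\\T<\gamma\leq2T}}(1+e(\rho))\leq3\mathcal{N}_{\mathrm{sing}}(T)=o(T\LL). \label{few}
\end{equation}
The horizontal distribution of $\ZZ$ is described by the symmetric measure
\begin{equation*}
\nu_T:=\frac{2\pi}{T\LL}\sum_{\rho\in\ZZ,\ T<\gamma\leq2T}w(\rho)\,\delta_{b_\rho}.
\end{equation*}
By (\ref{count}) and (\ref{few}), its mass tends to $d$. We pass to a subsequence along which $\nu_T$ converges weakly to a measure $\nu$ on the compact space $[-\infty,+\infty]$. This is the subsequence in Theorem \ref{thm_symmetry}. The weak density theorem is the following statement.

\begin{proposition}
\label{prop_density}
We have $\nu(\{+\infty\})=0$.
\end{proposition}

For $z=y+ix$ with $y>0$, and for $b_\rho>0$, consider the Green function of the half-plane and its sum over zeros:
\begin{equation*}
g(z,z_\rho):=\log\Big|\frac{z+\overline{z}_\rho}{z-z_\rho}\Big|\geq0,\qquad\GG(z):=\sum_{\rho\in\ZZ,\ \beta>1/2}w(\rho)g(z,z_\rho).
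\end{equation*}
A direct calculation gives
\begin{equation}
g(z,b+iv)\leq\frac{2yb}{(x-v)^2},\qquad\int g(z,b+iv)\,dv=2\pi\min\{y,b\}. \label{green}
\end{equation}
For a function $f$ on the critical line, let
\begin{equation*}
U_f(z):=\frac1\pi\int\frac{y}{y^2+(x-v)^2}\log^+|f(iv)|\,dv .
\end{equation*}
Finally, let $R:=\LL^{-1}H'/H+P$. This is the error in the approximation of the logarithmic derivative by a sum over primes.

\begin{lemma}
\label{lem_jensen}
Uniformly for $z$ in a fixed compact subset of $\re z>0$,
\begin{equation}
\log|R(z)|\leq-\re z+\GG(z)+U_R(z)+o(1). \label{jensen}
\end{equation}
Moreover, $\E U_R(y)\ll1$ uniformly for $0<y\leq T$.
\end{lemma}

\textbf{Proof:} We use Nevanlinna's formula for a half-plane (\cite{boas}, Section 6.5). It says that if $f\not\equiv0$ is holomorphic on $\re z\geq0$ and has polynomial growth there, then $\log|f(z)|$ equals the Poisson integral of its boundary values, minus the sum of the Green functions of the zeros of $f$, plus $a\re z$ for some constant $a\leq0$.

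Let $\kappa(s)$ be the product of $(s+i\tau_j-1)/(s+i\tau_j)$ over those $j$ for which $L(s,\pi_j)=\zeta(s+i\tau_j)$. Then $|\kappa|=1$ on the critical line, and $\kappa=1+o(1)$ for bounded $z$. Put
\begin{equation*}
f_0(s):=\kappa(s)\prod_jL(s,\pi_j),\qquad f_1(s):=\kappa(s)T^{s-1/2}R(s)f_0(s).
\end{equation*}
Both functions are holomorphic on $\re s\geq1/2$. For fixed $T$ both have polynomial growth there, because the Dirichlet series of $R$ contains only terms with $n>T$. The constant $a$ for $f_0$ is zero, since $f_0(\sigma)\rightarrow1$ as $\sigma\rightarrow+\infty$. The poles of $f_1/f_0$ in the half-plane are simple and belong to $\ZZ$. Subtracting the formula for $f_0$ from the formula for $f_1$, and using $w\geq1$ and $|T^{s-1/2}|=e^{\re z}$, we obtain (\ref{jensen}).

For the second claim, let $q(s)$ be the part of the sum in (\ref{partial}) with $\beta\leq1/2$. It has non-negative real part for $\re s>1/2$, so $|q|^{1/2}\leq\sqrt2\,\re(q^{1/2})$ there. A non-negative harmonic function is at least the Poisson integral of its boundary values. Therefore
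\begin{equation*}
\int_V^{V+1}|q(\tfrac12+i\tau)|^{1/2}d\tau\ll|q(\tfrac32+iV)|^{1/2}\ll\log^{1/2}(|V|+2).
\end{equation*}
The part with $\beta>1/2$ is treated in the same way in the left half-plane. So the same bound holds for the integral of $|H'/H|^{1/2}$. Since $\log^+|R|\ll1+|\LL^{-1}H'/H|^{1/2}+|P|$, Lemma \ref{lem_sums}(ii) gives
\begin{equation*}
\E\log^+|R(iv)|\ll\log(2+|v|/T).
\end{equation*}
It remains to integrate this against the Poisson kernel. $\square$

\textbf{Proof of Proposition \ref{prop_density}:} Let $\alpha:=\nu(\{+\infty\})$. Fix a large real $y$, and let $\Omega$ be the event $|R(y)|>e^{-\sqrt y}$. We write $o_y(1)$ for a quantity that depends only on $y$ and tends to zero as $y\rightarrow\infty$.

By Lemma \ref{lem_average} and (\ref{green}),
\begin{equation*}
\E\GG(y)\rightarrow\int\min\{y,b_+\}\,d\nu(b)=(\alpha+o_y(1))y .
\end{equation*}
On $\Omega$ we have $\GG(y)+U_R(y)\geq y-\sqrt y-o(1)$ by (\ref{jensen}). Markov's inequality gives
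\begin{equation}
\limsup_T\PP(\Omega)\leq\alpha+o_y(1). \label{omega}
\end{equation}

We now show that off $\Omega$ the zeros close to the line have full density. Let $k(b,x):=b/(b^2+x^2)$. By (\ref{hadamard}),
\begin{equation}
\sum_{\rho\in\ZZ}\big(w(\rho)-e(\rho)\big)k(y-b_\rho,x_\rho)=\frac d2+\re R(y)-\re P(y)+o(1). \label{poisson}
\end{equation}
We estimate the parts of the left side by Lemma \ref{lem_average}, using $\int|k(b,x)|dx\leq\pi$. The terms with $e(\rho)$ have $L^1$ norm $o(1)$ by (\ref{few}). We split the terms with $w(\rho)$ into sums $\Sigma_1,\Sigma_2,\Sigma_3$ over the ranges $|b_\rho|\leq y/2$, $y/2<|b_\rho|\leq y^2$ and $|b_\rho|>y^2$. Then
\begin{align*}
\limsup_T\E|\Sigma_1|&\leq\tfrac12\nu(\mathbb{R})=\frac d2-\alpha,\\
\limsup_T\E|\Sigma_2|&\leq\tfrac12\nu\{y/2\leq|b|<\infty\}=o_y(1).
\end{align*}
In $\Sigma_3$ we combine $\rho$ with $1-\overline{\rho}$. For $b>y^2$ the kernel of such a pair is $k(b+y,x)-k(b-y,x)$. Since $|\partial_bk(b,x)|\leq1/(b^2+x^2)$, the integral of its absolute value is at most
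\begin{equation*}
\pi\log\frac{b+y}{b-y}\ll\frac1y .
\end{equation*}
Hence $\limsup_T\E|\Sigma_3|=o_y(1)$. Also $\E|P(y)|\ll1/y$ by Lemma \ref{lem_sums}.

We integrate (\ref{poisson}) over the complement of $\Omega$, use (\ref{omega}), and let first $T$ and then $y$ tend to infinity. This gives
\begin{equation*}
\frac d2(1-\alpha)\leq\frac d2-\alpha .
\end{equation*}
Since $d<2$, it follows that $\alpha=0$. $\square$

\section{A substitute for Selberg's approximation formula}
\label{sec_approx}

Let $B(z):=\exp(A(z)-A(0))$. The next result says that, with high probability, a constant multiple of $H$ is holomorphic in a large rectangle and is very close to $BD$ on its right side.

\begin{proposition}
\label{prop_approx}
Fix $\eta$, $\varepsilon>0$, $0<\delta\leq1/10$ and $K\geq4$. Let $Y$ be sufficiently large, and then let $T$ be sufficiently large. With probability at least $1-\varepsilon$ there exist $y\in[Y,2Y]$, a number $\omega$ with $|\omega|=1$, and a function $G$ holomorphic on the rectangle
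\begin{equation*}
\mathcal{R}_y:=\{0\leq\re z\leq y,\ |\im z|\leq KY\},
\end{equation*}
such that

(i) $|G-BD|\leq e^{-y+5\delta Y}$ on the right side of $\mathcal{R}_y$;

(ii) $|G|\leq e^{2Y}$ and $|BD|\leq e^{2Y}$ on $\mathcal{R}_y$;

(iii) $|G(ix)-\omega e^{-idx}\overline{G(ix)}|\leq e^{-Y}$ for $|x|\leq KY$.
\end{proposition}

\textbf{Proof:} We first check that each of the following events has probability at least $1-\varepsilon/4$.

(a) $\sum_{\rho\text{ singular}}(1+e(\rho))/(1+x_\rho^2)\leq(KY)^{-3}$.

(b) For some $y\in[Y,2Y]$, we have $\GG\leq\delta Y$ on the right side of $\mathcal{R}_y$.

(c) $U_R\leq\delta Y$ and $U_{e^Q-D}\leq\delta Y$ at all points of $\mathcal{R}_{2Y}$ with $\re z\geq Y$.

(d) $|A-A(0)|\leq\delta Y$, $|D|\leq e^{\delta Y}$ and $|Q_2|\leq e^{-2Y}$ on $\mathcal{R}_{2Y}$.

The sum in (a) has expectation $o(1)$ by Lemma \ref{lem_average} and (\ref{few}).

For (b), we apply Lemma \ref{lem_average} to
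\begin{equation*}
k(b,v):=\frac1Y\int_Y^{2Y}\sup_{|x|\leq KY}g(y+ix,b+iv)\,dy\qquad(b>0).
\end{equation*}
If $|v|\geq2KY$, the supremum is at most $g(y,b+iv/2)$. For every $v$ it is at most $\log((y+b)/|y-b|)$, and the average of this over $y$ is $O(\min\{1,b/Y\})$. So (\ref{green}) gives $\int k(b,v)dv\ll K\min\{Y,b\}$, and
\begin{equation*}
\limsup_T\ \E\,\frac1Y\int_Y^{2Y}\sup_{|x|\leq KY}\GG(y+ix)\,dy\ll KY\int\min\{1,b_+/Y\}\,d\nu(b).
\end{equation*}
By Proposition \ref{prop_density}, the last integral tends to zero as $Y\rightarrow\infty$. Markov's inequality gives the claim for (b).

For (c), Harnack's inequality bounds $U_f$ on the set in question by $O_K(U_f(Y))$. We have $\E U_R(Y)\ll1$ by Lemma \ref{lem_jensen}. Since $\log^+|e^Q-D|\leq1+|Q|+|D|$, we also have $\E U_{e^Q-D}(Y)\ll_\eta1$ by Lemma \ref{lem_sums}. Markov's inequality applies again.

For (d), the suprema are attained on the boundary of the rectangle. By (\ref{sobolev}) and Lemma \ref{lem_sums}, their mean squares are $O(KY\log(KY))$, $O_\eta(KY)$ and $o(1)$ respectively. So Chebyshev's inequality gives the claim.

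Now suppose that all four events occur, and take $y$ from (b). By (a), every singular point has $|x_\rho|\geq2KY$. Hence the poles of $\LL^{-1}H'/H$ near $\mathcal{R}_y$ are simple, and their residues in the variable $z$ are positive integers. So there is a holomorphic function $G\not\equiv0$ on a neighborhood of $\mathcal{R}_y$ with $G'/G=\LL^{-1}H'/H$. By (b), it has no zeros on the right side. We normalize it so that the function
\begin{equation*}
f:=G\,B^{-1}e^{-Q-Q_2}
\end{equation*}
satisfies $f(y)=1$. Note that $f'/f=R$.

On the right side, (\ref{jensen}) gives $|R|\leq2e^{-y+2\delta Y}$. Integrating along this side and using (d), we find that
\begin{equation*}
G=Be^{Q}\big(1+O(KYe^{-y+2\delta Y})\big).
\end{equation*}
The function $T^{s-1/2}(e^Q-D)$ is bounded and holomorphic on $\re s\geq1/2$, so the logarithm of its modulus is at most $U_{e^Q-D}$. Hence $|e^Q-D|\leq e^{-y+\delta Y}$ on the right side. Since $|B|,|D|\leq e^{\delta Y}$, we obtain $G-BD=O(KYe^{-y+4\delta Y})$. This proves (i), and it shows that $|G|\leq2e^{2\delta Y}$ on the right side.

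The bound for $BD$ in (ii) follows from (d). To bound $G$, let $z=y+ix$ and $z_1=y_1+ix$, where $0\leq y_1\leq y$ and $|x|\leq KY$. By continuity we may assume that $x$ differs from every $x_\rho$. Integration of (\ref{hadamard}) gives
\begin{equation*}
\log|G(z_1)|\leq\log|G(z)|+\frac{d}{2}\,y+\sum_{\rho\in\ZZ}m(\rho)\log\Big|\frac{z_1-z_\rho}{z-z_\rho}\Big|+o(1).
\end{equation*}
First consider the points with $m(\rho)>0$. Those on the critical line contribute at most $0$. If $\beta>1/2$, then $\rho$ is paired with the point whose coordinate is $-\overline{z}_\rho$, and
\begin{equation*}
|z_1-z_\rho|\,|z_1+\overline{z}_\rho|\leq|z+\overline{z}_\rho|^2 .
\end{equation*}
So the pair contributes at most $m(\rho)g(z,z_\rho)$, and all such pairs contribute at most $\GG(z)\leq\delta Y$.

Next consider the points with $m(\rho)<0$. They are singular, so $\Delta:=|x-x_\rho|\geq|x_\rho|/2\geq2y$. For $0\leq r\leq y$ and every real $b$,
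\begin{equation*}
\frac{(\Delta^2+(r-b)^2)(\Delta^2+(r+b)^2)}{(\Delta^2+b^2)^2}=1+\frac{2r^2(\Delta^2-b^2)+r^4}{(\Delta^2+b^2)^2}=\exp\big(O(Y^2/\Delta^2)\big).
\end{equation*}
Hence each pair, and each point on the line, contributes $O(e(\rho)Y^2/x_\rho^2)$. By (a), the total is $O(1)$. Altogether, $\log|G(z_1)|\leq(3\delta+d)Y+O(1)\leq2Y$, which proves (ii).

On the critical line the sum in (\ref{hadamard}) vanishes by symmetry. So between the zeros of $G$,
\begin{equation*}
\frac{\partial}{\partial x}\arg G(ix)=\re\frac{G'}{G}(ix)=-\frac d2+O\Big(\frac1\LL\Big).
\end{equation*}
The jumps of the argument are $\pi$ times the jumps of the counting function of these zeros, and the latter are integers. Therefore $G(ix)/\overline{G(ix)}=\omega e^{-idx}(1+O(KY/\LL))$ for a constant $\omega$ of modulus one. Together with (ii), this gives (iii) for large $T$. $\square$

\section{Symmetry of the approximation}
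\label{sec_symmetry}

Let $\varphi$ and $\varphi^*$ be as in Theorem \ref{thm_symmetry}, and let $\psi$ and $\psi^*$ be their transforms. Then
\begin{equation}
\psi^*(ix)=e^{idx}\,\overline{\psi(ix)},\qquad X(\varphi)=\int\psi(ix)D(ix)\,dx, \label{fourier}
\end{equation}
and the second formula also holds for $\varphi^*$ and $\psi^*$. Choose $\delta\in(0,1/10]$ so that both test functions are supported in $(0,1-10\delta)$, and put $K:=(6/\delta)^{1/2}$. Define
\begin{equation*}
I(\varphi):=\int_{-KY}^{KY}\psi(ix)\,e^{-\delta x^2/Y}B(ix)D(ix)\,dx,
\end{equation*}
and define $I(\varphi^*)$ in the same way.

\begin{lemma}
\label{lem_reflection}
Fix $\eta$ and $\varepsilon>0$. If $Y$ is sufficiently large, and then $T$ is sufficiently large, the event
\begin{equation*}
\mathcal{A}:=\{|I(\varphi)|\leq|I(\varphi^*)|+\varepsilon\}
\end{equation*}
has probability at least $1-\varepsilon$.
\end{lemma}

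\textbf{Proof:} We work on the event of Proposition \ref{prop_approx} and integrate $\psi(z)e^{\delta z^2/Y}(G-BD)(z)$ around $\mathcal{R}_y$. On this rectangle,
\begin{equation*}
|\psi(z)|\ll_\varphi e^{(1-10\delta)\re z},\qquad|e^{\delta z^2/Y}|\leq e^{4\delta Y-\delta(\im z)^2/Y}.
\end{equation*}
On the right side, the integrand is $O(e^{-10\delta y+9\delta Y})=O(e^{-\delta Y})$ by part (i) of the proposition. On the two horizontal sides it is $O(e^{2Y+4\delta Y-6Y+2Y})=O(e^{-Y})$ by part (ii). By Cauchy's theorem,
\begin{equation*}
I(\varphi)=\int_{-KY}^{KY}\psi(ix)\,e^{-\delta x^2/Y}G(ix)\,dx+O_\varphi(Ye^{-\delta Y}),
\end{equation*}
and the same holds for $\varphi^*$. Now part (iii) and the first formula in (\ref{fourier}) give
\begin{equation*}
I(\varphi)=\omega\,\overline{I(\varphi^*)}+O_\varphi(Ye^{-\delta Y}).
\end{equation*}
The error is less than $\varepsilon$ for large $Y$. $\square$

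It remains to remove the factor $B$, which varies slowly when $\eta$ is small.

\textbf{Proof of Theorem \ref{thm_symmetry}:} In this proof the implied constants depend only on $H$ and $\varphi$. Let $T$ be so large that $\sum_{n\leq T}|h(n)|^2/n\leq2M_\eta$. Define
\begin{equation*}
W:=\int\frac{|A(ix)-A(0)|^2+|A'(ix)|^2}{(1+|x|)^{3/2}}\,dx,\qquad\mathcal{E}:=\{W\leq\eta^{1/4}\}.
\end{equation*}
The products $X(\varphi)(A(ix)-A(0))$ and $X(\varphi)A'(ix)$ are Dirichlet polynomials of length at most $T^{7/12+\eta}\leq T$. In each of them the two factors involve disjoint sets of primes, so the sum of the squared moduli of the coefficients factorizes. By (\ref{mvt}) and Lemma \ref{lem_sums}(i),
\begin{equation*}
\E|X(\varphi)|^2W\ll M_\eta\int\frac{\log(1+\eta^2x^2)+\eta^2}{(1+|x|)^{3/2}}\,dx\ll\eta^{1/2}M_\eta .
\end{equation*}
It follows that
\begin{equation}
\Vert X(\varphi)\one_{\mathcal{E}^c}\Vert_2\ll\eta^{1/8}M_\eta^{1/2}. \label{offE}
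\end{equation}

On $\mathcal{E}$, inequality (\ref{sobolev}) gives $|A(ix)-A(0)|\ll\eta^{1/8}(1+|x|)^{3/4}$ for all $x$. For small $\eta$ this implies
\begin{equation*}
|B(ix)-1|\ll\eta^{1/8}\exp\big((1+|x|)^{3/4}\big).
\end{equation*}
The exponential is integrable against $|\psi(ix)|$. Also $\Vert D(ix)\Vert_2\ll M_\eta^{1/2}$ uniformly in $x$, by (\ref{mvt}). Hence (\ref{fourier}) and Minkowski's inequality give
\begin{equation*}
\Vert(I(\varphi)-X(\varphi))\one_{\mathcal{E}}\Vert_2\ll M_\eta^{1/2}\Big(\eta^{1/8}+\int|\psi(ix)|\big(1-e^{-\delta x^2/Y}\one_{|x|\leq KY}\big)dx\Big).
\end{equation*}
For large $Y$ the right side is $O(\eta^{1/8}M_\eta^{1/2})$. The same estimate holds for $\varphi^*$.

On the event $\mathcal{A}$ of Lemma \ref{lem_reflection},
\begin{equation*}
|X(\varphi)|\leq|X(\varphi^*)|+|I(\varphi)-X(\varphi)|+|I(\varphi^*)-X(\varphi^*)|+\varepsilon .
\end{equation*}
We take $L^2$ norms over $\mathcal{A}\cap\mathcal{E}$ and add (\ref{offE}). This proves the theorem. $\square$

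\section{Moments of the approximation}
\label{sec_moments}

This section does not use (\ref{hyp}). Consider the measures
\begin{equation*}
\lambda_T:=\sum_{T^\eta<p\leq T}\frac{|c(p)|^2}{p}\,\delta_{\log p/\LL},\qquad\mu_T:=\sum_n\frac{|h(n)|^2}{n}\,\delta_{\log n/\LL}.
\end{equation*}
By (\ref{primes}), $\lambda_T$ converges weakly to the measure $\lambda$ with density $\theta/u$ on $(\eta,1]$. This is the spectral measure of a logarithmically correlated field: the real part of its Fourier transform is $\theta\log(1/(\eta|x|))+O(1)$ for $1\leq|x|\leq1/\eta$. The next lemma finds the spectral measure of the exponential of the field.

\begin{lemma}
\label{lem_spectrum}
The measures $\mu_T$ converge weakly to $\mu:=\sum_{k\geq0}\lambda^{*k}/k!$. Let $F(u):=\mu((-\infty,u])$. On $(0,1]$ the measure $\mu$ has the density $\theta F(u-\eta)/u$. As $\eta\rightarrow0$,
\begin{equation*}
F(u)/F(1)\rightarrow u_+^\theta\quad\text{uniformly for }u\leq1 .
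\end{equation*}
\end{lemma}

\textbf{Proof:} Put $r_p:=|c(p)|^2/p$ for $T^\eta<p\leq T$. If $n=\prod p^{k_p}$ is composed of these primes, the mass of $\mu_T$ at $\log n/\LL$ is $\prod r_p^{k_p}/(k_p!)^2$. The mass of $\sum_k\lambda_T^{*k}/k!$ at this point is $\prod r_p^{k_p}/k_p!$. The two agree for squarefree $n$, so the total mass of the difference is at most
\begin{equation*}
\Big(\sum_pr_p^2\Big)\exp\Big(\sum_pr_p\Big).
\end{equation*}
This is $o(1)$, because $\max r_p\rightarrow0$ and $\sum r_p\ll_\eta1$. The first claim follows.

Multiplication by $u$ is a derivation for convolution, so $u\mu=(u\lambda)*\mu$. This gives the formula for the density. In particular $F'(u)\leq\theta F(u)/u$ almost everywhere on $(0,1]$, and so $F(u-\eta)\geq(1-\eta/u)^\theta F(u)$ for $\eta<u\leq1$. Substituting this back, we get
\begin{equation*}
\frac{F'(u)}{F(u)}=\frac\theta u\Big(1+O\Big(\frac\eta u\Big)\Big),\qquad2\eta\leq u\leq1 .
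\end{equation*}
Hence $F(u)/F(1)\rightarrow u^\theta$ for each $u\in(0,1]$. The convergence is uniform because $F$ is monotone and the limit is continuous. $\square$

\textbf{Proof of Theorem \ref{thm_moments}:} (i) The measure $\mu$ has no atom at $1$, so $M_\eta=F(1)\geq1$. The length of $X(\varphi)$ is $o(T)$. By (\ref{mvt}) and Lemma \ref{lem_spectrum},
\begin{equation*}
V_\eta(\varphi)=\theta\int\varphi(u)^2\frac{F(u-\eta)}{u}\,du .
\end{equation*}
The claim follows on dividing by $F(1)$ and letting $\eta\rightarrow0$.

(ii) The sum $X(\varphi)-X_0(\varphi)$ runs over $n=pn_1$ with $p>T^{1/2}$ and $n_1<T^{1/12}$, and for such $n$ we have $h(n)=c(p)h(n_1)$. By (\ref{mvt}), this sum is asymptotically orthogonal to $X_0(\varphi)$. Its mean square tends to the integral of $\varphi^2$ against $\lambda|_{(1/2,1]}*\mu$. The density of $\lambda$ on $(1/2,1]$ is at most $2\theta$, so the density of this convolution is at most $2\theta F(u-1/2)$. Therefore $V^0_\eta(\varphi)$ exists, and
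\begin{equation*}
V_\eta^0(\varphi)\geq V_\eta(\varphi)-2\theta\int\varphi(u)^2F(u-\tfrac12)\,du .
\end{equation*}
Now (ii) follows from (i) and Lemma \ref{lem_spectrum}.

(iii) Let $u_1<7/12$ be the largest point of the support of $\varphi$. Choose $\eta=v_0<v_1<\dots<v_r=1/2$ with $v_i/v_{i-1}\leq7/(12u_1)$, and let $S_i$ be the part of $Q$ with $T^{v_{i-1}}<p\leq T^{v_i}$. Then
\begin{equation*}
X_0(\varphi)=\sum_{k_1,\ldots,k_r}\int\psi(ix)\prod_{j=1}^r\frac{S_j(ix)^{k_j}}{k_j!}\,dx,
\end{equation*}
where the sum is over the finitely many tuples with $\sum k_jv_{j-1}\leq u_1$. For these tuples $\sum k_jv_j\leq7/12$. It is enough to bound each product in $L^{12/5}$, uniformly in $x$.

Give each factor $S_j$ the weight $v_j$. We divide the factors into two groups of total weights at most $1/2$ and $1/3$. If some factor has weight at least $1/4$, it forms the first group by itself. Otherwise we put factors into the first group until its weight reaches $1/4$ or no factors are left. In either case the first group has weight at most $1/2$, and the remaining factors have weight at most $7/12-1/4=1/3$.

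Let $\Pi_1$ and $\Pi_2$ be the products of the two groups. Then $\Pi_1^2$ and $\Pi_2^3$ are Dirichlet polynomials of length at most $T$. In a product of $l$ of the sums $S_j$, each integer arises in at most $l!$ ways. By the Cauchy--Schwarz inequality, the sum of the squared moduli of its coefficients is at most $l!\,(\sum_pr_p)^l$, which is bounded for fixed $\eta$ and $l$. So (\ref{mvt}) shows that $\Vert\Pi_1\Vert_4$ and $\Vert\Pi_2\Vert_6$ are bounded. Since $1/4+1/6=5/12$, H\"older's inequality bounds $\Vert\Pi_1\Pi_2\Vert_{12/5}$. $\square$

\section{Conclusion}
\label{sec_conclusion}

We have proved that the number of zeros of odd order of a cuspidal $L$-function of degree three has the same order of magnitude as the number of all its zeros. The corresponding statement holds for the poles of a quotient of cuspidal $L$-functions of degrees $n+1$ and $n$.

The proof is by contradiction and gives no numerical value for the proportions. It also does not show that the zeros of odd order are simple, or that they lie on the critical line.

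A new idea seems to be needed for square roots in degree four, and for quotients whose degrees differ by two. In both cases $d=2$. Then the last inequality of Section \ref{sec_density} gives no information, and the frequencies $u$ and $d-u$ cannot both lie in $(0,1)$, which is the range where the mean value theorem applies.

\end{document}
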